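\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Pro}[theorem]{Proposition}
\newtheorem*{Mth}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{theorem}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\capc}{\mathbf{c}}
\newcommand{\eps}{\epsilon}
\newcommand{\IIm}{\operatorname{Im}}
\newcommand{\RRe}{\operatorname{Re}}

\begin{document}

\title{Needle limits in a supercritical regularized\\ Laplacian random growth model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the regularized Hastings--Levitov model, in which the $n$th particle has capacity
\[c_n=\capc|\Phi_{n-1}'(e^{\sigma+i\theta_n})|^{-\alpha},\]
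in the regime where all particles are much smaller than the regularization scale $\sigma$ and $\sigma\to0$. We prove that for every fixed $\alpha$ above an absolute constant, the model has one-dimensional scaling limits. If the initial disk carries a single slit of capacity $c_0$, where $\sigma\leq c_0\to0$, then the clusters converge to a disk with a macroscopic straight slit, and the rest of the boundary does not grow at all. This holds even for those $\sigma$ for which the unperturbed model is known to converge to a disk. If the seed has several tips, then the clusters converge to the geodesic Laplacian path model of Carleson and Makarov. The main step is to construct a travelling needle for the regularized dynamics and to prove that it is nonlinearly stable, so that tips neither split nor wander.
\end{abstract}

\tableofcontents

\section{Introduction}\label{intro}

Laplacian growth is expected to be unstable. A protrusion collects more harmonic measure than its surroundings, and if the growth rule rewards this strongly enough then the protrusion should develop into a finger. Hastings and Levitov \cite{HL98} introduced a family of models, built from compositions of conformal maps, in which the strength of this feedback is set by a parameter $\alpha$. They predicted disks for $\alpha<1$ and irregular clusters for $\alpha>1$. This paper concerns the second, supercritical, range.

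Write $\Delta=\{|z|>1\}$. For $t>0$, let $f_t$ be the conformal map of $\Delta$ onto $\Delta\setminus(1,1+d(t)]$ with $f_t(z)=e^tz+\OO(1)$ at infinity. We call $t$ the capacity of the slit; its length satisfies $d(t)\sim2t^{1/2}$ as $t\to0$. A \emph{seed} is a conformal map $\Phi_0$ of $\Delta$ onto the complement of a compact set $K_0$, with $\Phi_0(\infty)=\infty$ and $\Phi_0'(\infty)>0$. Let $\theta_1,\theta_2,\ldots$ be independent uniform angles, and fix $\alpha,\capc,\sigma>0$. The model $\mathrm{HL}(\alpha,\sigma)$ of Johansson Viklund, Sola and Turner \cite{JST15} is defined recursively by
\begin{equation}\label{model}
c_n=\capc|\Phi_{n-1}'(e^{\sigma+i\theta_n})|^{-\alpha},\qquad
\Phi_n(z)=\Phi_{n-1}\bigl(e^{i\theta_n}f_{c_n}(e^{-i\theta_n}z)\bigr).
\end{equation}
The cluster after $n$ arrivals is $K_n=\CC\setminus\Phi_n(\Delta)$. We measure time by capacity, and set
\[t_n=c_1+\cdots+c_n,\qquad n(t)=\min\{n\geq 0\colon t_n\geq t\}.\]
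The parameter $\sigma$ is the smallest scale on which the growth rule sees the cluster. A similar regularization of the Hele-Shaw flow was studied by Carleson and Makarov \cite{CM01}.

When the particles are much smaller than $\sigma$, the known scaling limits from the seed $\Phi_0(z)=z$ are disks. The case $\alpha=0$, where $\sigma$ plays no role, is due to Norris and Turner \cite{NT12}. In \cite{JST15} it is shown that the limit is a disk for \emph{every} $\alpha$ if $\sigma\gg(\log\capc^{-1})^{-1/2}$. Norris, Silvestri and Turner \cite{NST23,NST24} obtained disks when $\sigma$ is a power of $\capc$ and $\alpha\leq1$. Their linearization has unstable modes when $\alpha>1$, and the Loewner--Kufarev equation that formally describes the limit is then ill-posed. It is therefore not clear what a supercritical scaling limit should be.

One-dimensional limits have been established in the opposite regime, for the variant $\mathrm{ALE}(0,\eta)$ in which $|\Phi_n'|^{-\eta}$ is the density of the attachment angle. For $\eta>1$ and $\sigma$ much \emph{smaller} than a particle, Sola, Turner and Viklund \cite{STV19} proved convergence to a slit. Higgs \cite{Hig23} proved convergence to the Laplacian path model of \cite{CM02} when the seed has several slits. In these works each particle lands essentially on the tip of an earlier one, so the cluster remains a union of curves. The authors of \cite{STV19} report that simulations of $\mathrm{HL}(\alpha)$ with large $\alpha$ also suggest one-dimensional limits, and that this seems harder to prove. Hastings \cite{Has01} had argued, non-rigorously, that the dielectric breakdown model becomes one-dimensional for large exponents.

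We obtain one-dimensional limits for $\mathrm{HL}(\alpha,\sigma)$ with particles much smaller than $\sigma$. The mechanism is different from the one just described. Growth is now spread over a very large number of particles near each tip, and the shape of an individual particle is invisible. The tip is blunted at once, and one has to show that the blunted tip never splits or turns aside while it advances through about $\sigma^{-2}$ of its own widths. Informally, there is an absolute constant $\alpha_0$ such that if $\alpha\geq\alpha_0$, $\sigma\to0$ and $\capc\leq\sigma^{\alpha+24}$, then
\begin{itemize}
\item a disk with one microscopic slit, of capacity at least $\sigma$, grows a single straight needle;
\item a seed with finitely many tips grows along the geodesic Laplacian path model;
\item in both cases, macroscopic growth takes only $o(\capc^{-1})$ particles.
\end{itemize}
The range of parameters includes that of \cite{JST15} with $\sigma\to0$. Thus, for large $\alpha$, the disk limit of \cite{JST15} is replaced by a slit if the first particle alone is enlarged, although that particle still vanishes in the limit. As far as we know, these are the first non-circular scaling limits for $\mathrm{HL}(\alpha,\sigma)$ in which every particle is small compared with $\sigma$.

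Our results do not prove the full prediction of Hastings and Levitov. The constant $\alpha_0$ is large and we do not compute it, so the value $\alpha=2$ associated with diffusion-limited aggregation is not covered. Also, the seed has to supply a tip. We expect the noise to create one from an exact disk when $\sigma\ll(\log\capc^{-1})^{-1}$, but we do not prove this.

Section \ref{overview} states the results and describes the proofs, and Section \ref{prelim} contains notation and basic estimates. The randomness is removed in Section \ref{averaging}. Stability of needles is proved in Section \ref{needles}, and the two scaling limits are derived in Sections \ref{slitlimit} and \ref{pathlimit}.

\section{Overview of results}\label{overview}

Throughout, $\alpha\geq\alpha_0$ and $T>0$ are fixed, and we take limits in which
\begin{equation}\label{regime}
\sigma\to0,\qquad 0<\capc\leq\sigma^{\alpha+24}.
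\end{equation}
We consider two kinds of seeds.

A \emph{notched seed} has the form $\Phi_0=\Psi\circ f_{c_0}$. Here $\Psi$ is a fixed seed with $|\Psi'|$ bounded above and below by positive constants, and $c_0=c_0(\sigma)$ satisfies
\begin{equation}\label{notch}
\sigma^{2-\alpha_0/\alpha}\leq c_0\to0 .
\end{equation}
The main example is $\Psi(z)=z$. The choice $c_0=\sigma$ is always allowed, and for large $\alpha$ the notch need only be slightly longer than $\sigma$. The following is proved as Theorem \ref{Main1}.

\begin{Mth}[A microscopic notch grows into a slit]
For a notched seed, $\Phi_{n(t)}\to\Psi\circ f_t$ in probability, uniformly for $t\leq T$ and on compact subsets of $\Delta$. Moreover, $\capc\, n(T)\to0$ in probability.
\end{Mth}

A \emph{seed with tips} is a fixed seed $\Phi_0$, together with distinct points $e^{ia_1},\ldots,e^{ia_N}$, $N\geq1$, with two properties. First, $\Phi_0$ extends analytically to a neighbourhood of each $e^{ia_j}$, and $\Phi_0'$ has a simple zero there. Second, $|\Phi_0'|$ is bounded below outside every neighbourhood of these points. Examples are a line segment and a disk with finitely many radial slits.

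The geodesic Laplacian path model \cite{CM02} with exponent $\alpha$ is the Loewner chain $(\varphi_t)$ that starts from $\Phi_0$ and is driven by $\sum_jp_j(t)\delta_{\xi_j(t)}$, where the weights $p_j$ are continuous and positive, and
\begin{gather}
\dot\xi_j=\sum_{m\neq j}p_m\cot\frac{\xi_j-\xi_m}{2},\qquad \xi_j(0)=a_j,\label{xiode}\\
p_j=\frac{B_j^{-\alpha}}{\sum_mB_m^{-\alpha}},\qquad B_j(t)=\lim_{Y\downarrow0}\frac{|\varphi_t'(e^{Y+i\xi_j(t)})|}{Y}.\label{weights}
\end{gather}
(The exponent is called $\eta=\alpha-1$ in \cite{CM02}.) The following is proved as Theorem \ref{Main2}.

\begin{Mth}[Convergence to the Laplacian path model]
For a seed with tips, $\Phi_{n(t)}\to\varphi_t$ in probability, uniformly for $t\leq T$ and on compact subsets of $\Delta$.
\end{Mth}

The proofs have two stages. A martingale estimate first shows that the cluster is close to a Loewner chain $(F_t)$ whose driving measure is almost proportional to $|F_t'(x+i\sigma)|^{-\alpha}dx$, in logarithmic coordinates. The rest of the argument is deterministic and applies to every such chain. A Gr\"onwall argument cannot be used, since the feedback has a Lipschitz constant that is a power of $\sigma^{-1}$. Instead we magnify a neighbourhood of a tip by $\sigma^{-1}$ and speed up time by $\sigma^{-2}$. The magnified problem has a travelling wave, whose driving measure $\nu_*$ solves
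\begin{equation}\label{fixedpoint}
\nu_*(dx)\propto\Bigl|\int\frac{\nu_*(dx')}{x'-x-i}\Bigr|^{\alpha}dx .
\end{equation}
Theorem \ref{stability} shows that the magnified driving measure converges to $\nu_*$ at a polynomial rate. As in \cite{STV19,Hig23}, we work with the reverse Loewner flow. Our main tool is the exact identity \eqref{key}, which expresses the deviation of $\log F_t'$ from the travelling wave as an integral of the past deviations of the driving measure.

\subsection*{A heuristic for large $\alpha$}

Near the tip of a slit, $F'$ is proportional to the magnified coordinate $z$. The driving measure therefore has density roughly $(1+x^2)^{-\alpha/2}$, of width $\alpha^{-1/2}$. Perturbations of its shape are damped by a negative power of $\alpha$, but perturbations of its position are not. Linearizing, the mean position $m$ satisfies
\[m(\tau)\approx\int_0^\infty 3(1+2s)^{-5/2}\,m(\tau-s)\,ds .\]
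This kernel has mass one, as translation invariance requires, and so gives no contraction. We therefore measure position from a moving centre $\xi$ defined by $\xi'=m-\xi$. The offset $y=m-\xi$ then satisfies $y\approx-\kappa*y$, where
\begin{equation}\label{kappa}
\kappa(s)=(1+2s)^{-3/2}-3(1+2s)^{-5/2},\qquad\int_0^\infty|\kappa(s)|\,ds=\frac{4}{3\sqrt3}<\frac45 .
\end{equation}
The last inequality is what makes the needle stable.

\section{Preliminaries}\label{prelim}

\subsection*{Notation}

The letter $A$, and the constants implicit in $\OO(\cdot)$, denote absolute constants. The letter $C$ denotes constants that may depend on $\alpha$, $T$ and the fixed data of the seed, but not on $\sigma$, $\capc$ or $c_0$. We take $\alpha_0\geq4000$ large enough for the finitely many requirements below. Once $\alpha$, $T$ and the seed data are fixed, $\sigma$ is assumed to be sufficiently small.

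We use logarithmic coordinates. To a map $\Phi$ on $\Delta$ we associate the $2\pi$-periodic holomorphic function $F(w)=\overline{\Phi(e^{i\bar w})}$ on the upper half-plane $\HH$. Then $|F'(x+iY)|=e^Y|\Phi'(e^{Y+ix})|$. The Loewner equation driven by measures $\mu_t$ on $\RR/2\pi\ZZ$ becomes
\[\partial_tF_t=F_t'P_t,\qquad P_t(w)=-\int\cot\frac{w-x}{2}\,\mu_t(dx).\]
All our driving measures have mass at most $N$. For fixed $t$, the reverse flow is given by $\partial_sh_s=P_{t-s}(h_s)$ and $h_0(w)=w$. It satisfies $F_t=F_{t-s}\circ h_s$, and $\IIm h_s$ increases with $s$. We write $\gamma[F]$ for the probability measure proportional to $|F'(x+i\sigma)|^{-\alpha}dx$.

For a notched seed we put $N=1$, $a_1=0$ and $\ell=c_0^{1/2}$. For a seed with tips we put $\ell=1$. In both cases
\[\ell\geq\sigma^{1-\chi},\qquad\text{where }\chi=\frac{\alpha_0}{2\alpha}\leq\frac12 .\]
We set $R=\sigma^{-\chi/100}$. Then $R\to\infty$, $R\leq\sigma^{-1/200}$ and $R^{-\alpha}\leq\sigma^{20}$.

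\subsection*{Estimates}

The classical distortion theorems \cite{Pom75} give $|\phi''(0)/\phi'(0)|\leq4$ for univalent $\phi$ on the unit disk, and $1-|z|^{-2}\leq|\Phi'(z)/\Phi'(\infty)|\leq(1-|z|^{-2})^{-1}$ for univalent $\Phi$ on $\Delta$ fixing $\infty$. Hence, for $t\leq T$,
\begin{equation}\label{koebe}
\Bigl|\frac{F_t''(w)}{F_t'(w)}\Bigr|\leq A\Bigl(1+\frac1{\IIm w}\Bigr),\qquad
\frac{\IIm w}{C}\leq|F_t'(w)|\leq\frac{C}{\IIm w},
\end{equation}
where the second estimate is for bounded $\IIm w$. The Schwarz--Pick inequality $|P'|\leq\IIm P/\IIm w$ and the bound $|P|\leq N\coth(\IIm w/2)$ give
\begin{equation}\label{pick}
|h_s'(w)|\geq\frac{\IIm w}{\IIm h_s(w)},\qquad \IIm h_s(w)\leq\IIm w+C .
\end{equation}

\begin{lemma}\label{loewnerstab}
Let $F$ and $\tilde F$ be Loewner chains with $F_0=\tilde F_0$, and let $0<Y\leq1$. Suppose that $M_t=\int_0^t(\tilde P_s-P_s)ds$ satisfies $|M_t(w)|\leq\eta$ for $t\leq T$ and $\IIm w\geq Y/4$. Then, for $t\leq T$ and $Y\leq\IIm w\leq2$,
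\[|\tilde F_t(w)-F_t(w)|\leq C\eta Y^{-3},\qquad|\tilde F_t'(w)/F_t'(w)-1|\leq C\eta Y^{-5}.\]
\end{lemma}
\begin{proof}
Let $Y/2\leq\IIm w\leq3$, let $h$ be the reverse flow of $F$ from time $t$, and put $w_u=h_{t-u}(w)$ and $J(u)=\tilde F_u'(w_u)$. Differentiating $\tilde F_u(w_u)$ in $u$ gives
\[\tilde F_t(w)-F_t(w)=\int_0^tJ(u)(\tilde P_u-P_u)(w_u)\,du=\int_0^tJ(u)\Bigl(\frac{d}{du}M_u(w_u)+(M_u'P_u)(w_u)\Bigr)du .\]
By \eqref{koebe}, \eqref{pick} and Cauchy's estimate, $|J|\leq CY^{-1}$, $|dJ/du|\leq CY^{-3}$ and $|M_u'P_u|\leq C\eta Y^{-2}$. Integration by parts gives the first bound. The second follows from Cauchy's estimate and \eqref{koebe}.
\end{proof}

For measurable $p\colon[0,T]\to[0,1]^N$, let $\xi[p]$ be the solution of \eqref{xiode}.

\begin{lemma}\label{gap}
There is $g\in(0,1]$, independent of $p$, such that the points $\xi_j[p]$ stay at distance at least $2g$ from each other on the circle during $[0,T]$.
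\end{lemma}
\begin{proof}
Order the points and extend them periodically, and let $D_m=\min_j(\xi_{j+m}-\xi_j)$, so that $D_N=2\pi$. Suppose that $m<N$ and $D_{m+1}\geq2b$ throughout, where $b\leq1$. Consider a block $\xi_j,\ldots,\xi_{j+m}$ whose length $D$ is at most $b$. The points of the block make a non-negative contribution to $\dot D$. All other points are at distance at least $b$ from the block, and contribute at least $-ANb^{-2}D$. So $D_m\geq\min(D_m(0),b)e^{-ANT/b^2}$. Downward induction on $m$ gives a bound for $D_1$.
\end{proof}

We set $r=g/4$. Given points $\xi_j(t)$ with $\xi_j(0)=a_j$, we let $\rho_t(w)$ be the minimum of $r$ and the distance from $w$ to $\{\xi_1(t),\ldots,\xi_N(t)\}+2\pi\ZZ$.

\begin{lemma}\label{seeds}
Both kinds of seeds have the following properties, for $w\in\HH$.
\begin{enumerate}
\item[(S1)] $|F_0'(w)|\geq C^{-1}\rho_0(w)/(\ell+\rho_0(w))$.
\item[(S2)] For each $b>0$, $|F_0'(w)|\leq C(b)\rho_0(w)/(\ell+\rho_0(w))$ whenever $b\rho_0(w)\leq\IIm w\leq1/b$.
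\item[(S3)] The derivative of $\log(F_0'(w)/(w-a_j))$ is bounded by $C/\ell$ for $|w-a_j|\leq\ell/C$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a seed with tips these follow directly from the definition. For a notched seed, $F_0=F_\Psi\circ h$, where $F_\Psi$ corresponds to $\Psi$ and $\cos(h/2)=e^{c_0/2}\cos(w/2)$. Thus $|F_\Psi'(h)|$ is comparable to $e^{\IIm h}$, and
\[h'(w)=\frac{v}{(v^2-\lambda)^{1/2}},\qquad v=\sin\frac w2,\quad\lambda=1-e^{-c_0}\asymp\ell^2.\]
Now (S1) follows from $|v^2-\lambda|^{1/2}\leq|v|+\lambda^{1/2}$. In the region in (S2), $|v|$ is comparable to $\rho_0$, and both $|v\pm\lambda^{1/2}|$ are comparable to $\rho_0+\ell$. For $|w|\leq\ell/10$ we have $|v|^2\leq\lambda/10$, $|h'|\leq A$ and $\IIm h\geq\ell/A$. So (S3) follows from the formula for $h'$ and from \eqref{koebe} applied to $F_\Psi$.
\end{proof}

\section{Averaging the driving measure}\label{averaging}

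We call a Loewner chain $(F_t)_{t\leq T}$ started from the seed \emph{admissible} if its driving measures $\mu_t$ are probability measures and, in total variation,
\[\|\mu_t-\gamma_t\|_{TV}\leq\sigma^4\quad\text{for all }t\leq T,\qquad\text{where }\gamma_t=\gamma[F_t].\]
Let $\tilde F$ be the chain driven by $\delta_{\theta_n}$ on each interval $[t_{n-1},t_n)$. Then $\tilde F_{t_n}$ corresponds to $\Phi_n$. By the distortion theorem and \eqref{regime}, all capacities satisfy $c_n\leq\bar c:=C\sigma^{24}$. They are also bounded below by a positive number for as long as $t_{n-1}\leq T$, so $n(T)$ is bounded.

\begin{Pro}\label{average}
With probability at least $1-C\sigma$, there is an admissible chain $F$ such that $|\tilde F_t-F_t|+|\tilde F_t'/F_t'-1|\leq C\sigma^5$ for $t\leq T$ and $\sigma\leq\IIm w\leq2$.
\end{Pro}
\begin{proof}
Put $\pi_n=\gamma[\tilde F_{t_{n-1}}]$, and let $F$ be driven by $\mu_t=\pi_n$ for $t\in[t_{n-1},t_n)$. Let $\mathcal F_n$ be generated by $\theta_1,\ldots,\theta_n$. By \eqref{model}, for bounded $\phi$,
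\begin{equation}\label{sizebias}
\EE[c_n\phi(\theta_n)\mid\mathcal F_{n-1}]=\EE[c_n\mid\mathcal F_{n-1}]\int\phi\,d\pi_n .
\end{equation}
Hence, for each $m\geq1$,
\[X_n^{(m)}=\sum_{k\leq n\wedge n(T)}c_k\Bigl(e^{-im\theta_k}-\int e^{-imx}\pi_k(dx)\Bigr)\]
is a martingale. By Doob's inequality, $\EE\sup_n|X_n^{(m)}|^2\leq16\bar c(T+\bar c)$. Since $-\cot(u/2)=i+2i\sum_{m\geq1}e^{imu}$ on $\HH$, the function $M_t$ of Lemma \ref{loewnerstab} satisfies
\[\sup_{t\leq T,\ \IIm w\geq\sigma/4}|M_t(w)|\leq2\sum_{m\geq1}e^{-m\sigma/4}\Bigl(\sup_n|X_n^{(m)}|+2\bar c\Bigr).\]
The right-hand side has mean at most $C\sigma^{11}$, so it is at most $\sigma^{10}$ with probability at least $1-C\sigma$. On this event, Lemma \ref{loewnerstab} with $Y=\sigma$ gives the stated bound. By \eqref{koebe}, $|\partial_t\log\tilde F_t'|\leq C\sigma^{-2}$ on the line $\IIm w=\sigma$. So for $t\in[t_{n-1},t_n)$ the ratio $\tilde F_{t_{n-1}}'/F_t'$ is within $C\sigma^5$ of $1$ on this line. Therefore $F$ is admissible.
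\end{proof}

\section{Stability of needles}\label{needles}

This section is deterministic. We first construct the travelling wave. For a signed measure $\nu$ on $\RR$, set
\[\|\nu\|=\int x^2(1+|x|)^3|\nu|(dx),\qquad P_\nu(z)=\int\frac{\nu(dx)}{x-z},\qquad Q_\nu(z)=\frac1{z^2}\int\frac{x^2\,\nu(dx)}{x-z}.\]
If $\nu$ is a probability measure with mean $y$, then
\begin{equation}\label{expansion}
P_\nu(z)=-\frac1z-\frac{y}{z^2}+Q_\nu(z).
\end{equation}
For $\IIm z\geq1$ we have $|z|\leq(1+|x|)|x-z|$. Hence, for any signed $\nu$,
\begin{equation}\label{Qbound}
|Q_\nu^{(n)}(z)|\leq A\|\nu\||z|^{-3-n},\qquad n=0,1,2,\quad\IIm z\geq1 .
\end{equation}
We write $\langle\phi\rangle=\alpha^{1/2}\int\phi(x)(1+x^2)^{-\alpha/3}dx$, and use repeatedly that
\begin{equation}\label{moments}
\langle|x|^n(1+|x|)^m\rangle\leq A\alpha^{-n/2},\qquad0\leq n,m\leq12 .
\end{equation}

\begin{lemma}\label{profile}
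Equation \eqref{fixedpoint} has a symmetric probability solution $\nu_*=q(x)dx$ with $\|\nu_*\|\leq A/\alpha$. Put $G=-1/P_{\nu_*}$, so that $q(x)=|G(x+i)|^{-\alpha}/Z_*$ for a constant $Z_*$. Then
\begin{gather}
\Bigl|\frac{d^n}{dz^n}\log\frac{G(z)}{z}\Bigr|\leq A\alpha^{-1}|z|^{-2-n},\qquad n=0,1,2,\quad\IIm z\geq1,\label{Gbound}\\
q(x)\leq A\alpha^{1/2}(1+x^2)^{-\alpha/2},\qquad\alpha\int x^2q(x)\,dx=1+\OO(\alpha^{-1}).\label{qbound}
\end{gather}
\end{lemma}
\begin{proof}
Let $\mathcal S$ be the set of symmetric probability measures with $\|\nu\|\leq\alpha^{-1/2}$. It is complete for the metric $\|\nu-\tilde\nu\|$. For $\nu\in\mathcal S$, let $\mathcal T\nu$ be the probability measure proportional to $|P_\nu(x+i)|^\alpha dx$. By \eqref{expansion}, its density is proportional to $(1+x^2)^{-\alpha/2}e^{\alpha\psi_\nu(x)}$, where
\[\psi_\nu(x)=\log|1-(x+i)Q_\nu(x+i)|-\log|1-iQ_\nu(i)| .\]
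This function is even and vanishes at $0$. So \eqref{Qbound} gives
\[|\psi_\nu(x)-\psi_{\tilde\nu}(x)|\leq A\|\nu-\tilde\nu\|\min(x^2,1),\qquad \nu,\tilde\nu\in\mathcal S.\]
Taking $\tilde\nu=\delta_0$ shows that $|\psi_\nu|\leq\frac16\log(1+x^2)$. The density of $\mathcal T\nu$ is therefore at most $A\alpha^{1/2}(1+x^2)^{-\alpha/3}$, and $\|\mathcal T\nu\|\leq A/\alpha$. The same bound holds for the densities obtained by interpolating linearly between $\psi_\nu$ and $\psi_{\tilde\nu}$. Differentiating along this interpolation,
\[\|\mathcal T\nu-\mathcal T\tilde\nu\|\leq A\alpha\|\nu-\tilde\nu\|\Bigl(\langle x^4(1+|x|)^3\rangle+\langle x^2\rangle\langle x^2(1+|x|)^3\rangle\Bigr)\leq\frac A\alpha\|\nu-\tilde\nu\| .\]
So $\mathcal T$ has a fixed point $\nu_*\in\mathcal S$, and $\|\nu_*\|\leq A/\alpha$. Since $G(z)/z=(1-zQ_{\nu_*}(z))^{-1}$, \eqref{Gbound} follows from \eqref{Qbound}. Finally $\alpha\psi_{\nu_*}=\OO(\min(x^2,1))$, which gives \eqref{qbound}.
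\end{proof}

Deviations from the travelling wave will be measured using
\[\eps=\alpha^{-3/4},\qquad\omega(\tau)=(1+\tau/L)^{-2/3}.\]
We choose the absolute constant $L\geq1$ so that, for all $\tau\geq0$,
\begin{equation}\label{conv}
\int_0^\tau\omega(\tau-s)|\kappa(s)|\,ds\leq\frac45\omega(\tau),\qquad\int_0^\tau\frac{\omega(\tau-s)}{(1+s)^{3/2}}\,ds\leq A\omega(\tau).
\end{equation}
This is possible by \eqref{kappa} and dominated convergence. Indeed, for $s\leq(L+\tau)/2$ the ratio $\omega(\tau-s)/\omega(\tau)$ is at most $\min(2,1+s/L)$, and the remaining values of $s$ contribute at most $AL^{-1/2}\omega(\tau)$. We also have
\begin{equation}\label{omegaint}
\int_0^\tau\omega(s)\,ds\leq A\min(\tau^{1/2},\tau^{1/3}).
\end{equation}

Now let $F$ be an admissible chain. Given centres $\xi_j(t)$, let $I_j=[\xi_j-\sigma R,\xi_j+\sigma R]$ and $p_j=\gamma_t(I_j)$. Let $\nu_j$ be the law of $(x-\xi_j)/\sigma$ under $\gamma_t$ conditioned on $I_j$, and let $y_j$ be its mean. We define the centres, and a local time $\tau_j$ for each tip, by
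\begin{equation}\label{centres}
\dot\xi_j=\sum_{m\neq j}p_m\cot\frac{\xi_j-\xi_m}{2}+\frac{2p_j}{\sigma}y_j,\qquad\dot\tau_j=\frac{2p_j}{\sigma^2},\qquad\xi_j(0)=a_j,\quad\tau_j(0)=0 .
\end{equation}
Note that $\tau_j\leq2T\sigma^{-2}$, so that $\omega(\tau_j)\geq\sigma^{4/3}/C$.

\begin{theorem}\label{stability}
There is $p_0>0$ such that, for all small $\sigma$ and every admissible chain, \eqref{centres} has a solution on $[0,T]$. At all times, and for all $j$,
\begin{enumerate}
\item[(B1)] $|y_j|\leq\eps\,\omega(\tau_j)$ and $\|\nu_j-\nu_*\|\leq\alpha^{-1}\omega(\tau_j)$;
\item[(B2)] $\sum_mp_m\geq1-\sigma^4$ and $p_j\geq p_0$;
\item[(B3)] the centres are at distance at least $g$ from each other.
\end{enumerate}
Moreover, with $p=(p_1,\ldots,p_N)$,
\begin{equation}\label{drift}
|\xi_j-\xi_j[p]|\leq C\sigma^{1/3},\qquad|F_t'(\xi_j+i\sigma)|\leq C\sigma/\ell .
\end{equation}
\end{theorem}
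\begin{proof}
The right-hand sides in \eqref{centres} are continuous in $t$ and smooth in the centres. So the solution exists while the centres stay apart, and the quantities in (B1)--(B3) are continuous in $t$. It is thus enough to assume (B1)--(B3) on $[0,t)$ and to deduce them with strict inequalities at time $t$. For $t=0$ the assumption is empty.

By (B1) and \eqref{omegaint}, the last term in the equation for $\xi_j$ has total integral at most $\sigma\int|y_j|d\tau_j\leq C\sigma^{1/3}$. The remaining terms are Lipschitz on configurations with gaps at least $g$. Gr\"onwall's lemma gives the first bound in \eqref{drift}, and Lemma \ref{gap} then gives (B3) strictly. The strict forms of (B2) and (B1) are Lemmas \ref{away} and \ref{improve} below. Lemma \ref{away} also specifies $p_0$ and contains the second bound in \eqref{drift}.
\end{proof}

For the rest of the section we assume (B1)--(B3) on $[0,t)$. In particular $\|\nu_j\|\leq A/\alpha$ there.

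\begin{lemma}\label{field}
At any time before $t$, let $\IIm w\geq\sigma$ and $k=(w-\xi_j)/\sigma$. If $|w-\xi_j|\leq r$, then
\begin{equation}\label{split}
P(w)+\dot\xi_j=\frac{2p_j}{\sigma}\bigl(P_{\nu_j}(k)+y_j\bigr)+V(w),\qquad|V|\leq C|w-\xi_j|,\quad|V'|+|V''|\leq C .
\end{equation}
If $w$ is at distance at least $r$ from all centres, then $|P'(w)|\leq C$. These constants depend only on $N$ and $g$. In all cases,
\begin{equation}\label{imlower}
\IIm P(w)\geq\frac{p_j\IIm w}{4|w-\xi_j|^2}.
\end{equation}
Along any reverse flow line starting at height at least $\sigma$, let $\sigma|k|$ denote the distance to $\xi_j+2\pi\ZZ$. Then
\begin{equation}\label{occupation}
\int|k|^{-5/2}d\tau_j\leq16,\qquad\int\frac{\omega(\tau_j)}{|k|}\,d\tau_j\leq A .
\end{equation}
\end{lemma}
\begin{proof}
The driving measure is the sum of the restrictions of $\gamma$ to the arcs $I_m$ and a signed measure of total variation at most $2\sigma^4$. The latter contributes at most $A\sigma^{3-n}$ to $P^{(n)}$, for $n\leq2$. For the arc $I_j$, write $\cot(u/2)=2/u+\OO(u)$; the first part gives the term $P_{\nu_j}$. For $m\neq j$, the contribution of $I_m$ is smooth near $\xi_j$. It cancels the $m$th term of $\dot\xi_j$ up to an error $C(|w-\xi_j|+\sigma)$, because $\int|x|d\nu_m\leq1$. This proves \eqref{split}, and the bound on $P'$ is similar.

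The partial fraction expansion of the cotangent shows that $\IIm(-\cot(u/2))\geq\IIm(-2/u)$ on $\HH$. The driving measure gives mass at least $p_j/2$ to $[\xi_j-\sigma,\xi_j+\sigma]$, and \eqref{imlower} follows. In local time, \eqref{imlower} says that $\IIm k\geq1$ increases at rate at least $\IIm k/(8|k|^2)$. Hence
\[\int|k|^{-5/2}d\tau_j\leq8\int_1^\infty v^{-3/2}dv=16.\]
The last bound follows from H\"older's inequality, since $\omega\in L^{5/3}(0,\infty)$.
\end{proof}

We next show that almost no growth takes place away from the centres.

\begin{lemma}\label{away}
At time $t$ we have $\sum_mp_m\geq1-\sigma^5$, $p_j\geq1/C_1$ and $|F_t'(\xi_j+i\sigma)|\leq C\sigma/\ell$. The constant $C_1$ does not depend on $p_0$, and we take $p_0=1/(2C_1)$.
\end{lemma}
\begin{proof}
No constant in this proof depends on $p_0$. Let $\IIm w=\sigma$ and $\rho(s)=\rho_{t-s}(h_s(w))$. While $h_s$ is within distance $r$ of $\xi_j$, \eqref{split} shows that the derivative of $\log(|h_s'|\rho(s))$ is within $C$ of
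\[\frac{2p_j}{\sigma^2}\RRe\Bigl(P_{\nu_j}'(k)+\frac{P_{\nu_j}(k)+y_j}{k}\Bigr).\]
The terms of order $k^{-2}$ in \eqref{expansion} cancel, so the bracket is $\OO(|y_j||k|^{-1}+|k|^{-4})$. By \eqref{occupation}, its integral in local time is $\OO(1)$. Away from the centres, the derivative of $\log(|h_s'|\rho(s))$ is $\RRe P'$, which is bounded. Therefore
\begin{equation}\label{rough}
C^{-1}\rho_t(w)\leq|h_s'(w)|\rho(s)\leq C\rho_t(w),\qquad0\leq s\leq t .
\end{equation}
For $w_j=\xi_j(t)+i\sigma$, combining \eqref{rough} with \eqref{pick} gives
\begin{equation}\label{cone}
C^{-1}\rho_{t-s}(h_s(w_j))\leq\IIm h_s(w_j)\leq C .
\end{equation}
Since $F_t'=F_0'(h_t)h_t'$, properties (S1) and (S2) now yield
\begin{equation}\label{twosided}
|F_t'(w)|\geq\frac{\rho_t(w)}{C(\ell+\rho_0(h_t(w)))},\qquad|F_t'(w_j)|\leq\frac{C\sigma}{\ell+\rho_0(h_t(w_j))}.
\end{equation}
We claim that
\begin{equation}\label{ratio}
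|F_t'(w)|\geq C^{-1}R\,|F_t'(w_j)|\qquad\text{if }\RRe w\notin\textstyle\bigcup_mI_m .
\end{equation}
If $\ell=1$, this is immediate from \eqref{twosided}.

For a notched seed, $N=1$ and $p_1\geq1/2$. By \eqref{split}, $|\rho'(s)|\leq C/\rho(s)+2p_1|y_1|/\sigma$. By \eqref{omegaint}, the last term has integral at most $A\sigma\tau_1^{1/2}\leq At^{1/2}$. Hence $\rho_0(h_t(w))\leq C(\rho_t(w)+t^{1/2})$. On the other hand, \eqref{imlower} and \eqref{cone} show that $(\IIm h_s(w_1))^2$ increases at rate at least $1/C$ while $h_s(w_1)$ is within distance $r$ of the centre. Once it reaches distance $r$, its height is at least $1/C$. So $\rho_0(h_t(w_1))\geq t^{1/2}/C$. Now \eqref{twosided} gives
\[\frac{|F_t'(w)|}{|F_t'(w_1)|}\geq\frac{\rho_t(w)}{C\sigma}\cdot\frac{\ell+t^{1/2}}{\ell+t^{1/2}+\rho_t(w)}\geq\frac{\min(\rho_t(w),\ell)}{C\sigma}\geq\frac RC ,\]
which proves the claim.

By \eqref{koebe}, $|F_t'(x+i\sigma)|$ is comparable to $|F_t'(w_j)|$ for $|x-\xi_j|\leq\sigma$. So \eqref{ratio} shows that the complement of the arcs has $\gamma_t$-measure at most $C\sigma^{-1}R^{-\alpha}\leq\sigma^5$. This also bounds $p_1$ from below when $N=1$. When $\ell=1$, \eqref{twosided} shows that the integral of $|F_t'(x+i\sigma)|^{-\alpha}$ is at least $\sigma^{1-\alpha}/C$ over each $I_j$, and at most $C\sigma^{1-\alpha}$ over the circle. Thus $p_j\geq1/C_1$.
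\end{proof}

We turn to the neighbourhood of a single tip. Fix $j$, write $\tau=\tau_j(t)$, and regard $\nu=\nu_j$ and $y=y_j$ as functions of local time. Put
\[S_0=\sigma^{-39/20},\qquad S=\min(\tau,S_0).\]
For $0\leq s\leq S$, let $t(s)$ be the time at which the local time equals $\tau-s$. The magnified reverse flow is
\[k_s(z)=\sigma^{-1}\bigl(h_{t-t(s)}(\xi_j(t)+\sigma z)-\xi_j(t(s))\bigr).\]
We consider $z=x+i$ with $|x|\leq R$, so that $\IIm k_s\geq1$. By \eqref{split}, as long as $\sigma|k_s|\leq r$,
\begin{equation}\label{kode}
\partial_sk=P_{\nu}(k)+y+W(k),\qquad|W|\leq C\sigma^2|k|,\quad|W'|\leq C\sigma^2,\quad|W''|\leq C\sigma^3 .
\end{equation}
Here, and below, $\nu$, $y$ and $W$ are taken at local time $\tau-s$.

\begin{lemma}\label{flow}
For $s\leq S$, the flow satisfies $\sigma|k_s|\leq r$ and
\begin{equation}\label{flowbounds}
|k_s^2-z^2+2s|\leq A\eps(|z|^2+s),\qquad\frac{(1+s)^{1/2}}{2|z|}\leq\IIm k_s\leq|k_s|\leq A|z|(1+s)^{1/2}.
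\end{equation}
\end{lemma}
\begin{proof}
By \eqref{kode} and \eqref{expansion}, $|\partial_sk^2+2|\leq A\alpha^{-1}+A|y||k|+C\sigma^2|k|^2$. Let $m_s=\sup_{s'\leq s}|k_{s'}|$. Since $\omega$ is decreasing, (B1) and \eqref{omegaint} give
\[|k_s^2-z^2+2s|\leq A\alpha^{-1}s+A\eps\,m_ss^{1/2}+C\sigma^2S_0\,m_s^2 .\]
As $\sigma^2S_0\to0$, it follows that $m_s^2\leq A(|z|^2+s)$. In particular $\sigma m_s\to0$, so \eqref{kode} remains valid up to time $S$, and the first and last bounds in \eqref{flowbounds} hold. For $s\geq|z|^2$, the first bound gives $(\IIm k_s)^2\geq-\RRe k_s^2\geq s/2$. For $s\leq|z|^2$, we use $\IIm k_s\geq1$.
\end{proof}

We compare $F_t'$ with the travelling wave through the function
\[D_t(z)=\log\frac{F_t'(\xi_j(t)+\sigma z)}{G(z)}.\]
By \eqref{expansion}, equation \eqref{kode} can be written as
\[\partial_sk=P_{\nu_*}(k)+E_s(k),\qquad E_s(k)=y(1-k^{-2})+Q_{\nu-\nu_*}(k)+W(k).\]
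Since $G=-1/P_{\nu_*}$, we have $P_{\nu_*}'+P_{\nu_*}G'/G=0$. Therefore
\begin{equation}\label{cancel}
\partial_s\log\bigl(k_s'\,G(k_s)\bigr)=\Theta_s(k_s),\qquad\text{where }\Theta_s=E_s'+E_s\,G'/G .
\end{equation}
Integrating and using the chain rule, we obtain, modulo $2\pi i$,
\begin{equation}\label{key}
D_t(z)=D_{t(S)}(k_S(z))+\int_0^S\Theta_s(k_s(z))\,ds .
\end{equation}
From (B1), \eqref{Qbound}, \eqref{Gbound} and \eqref{kode},
\begin{align}
|\Theta_s(k)|&\leq A\eps\,\omega(\tau-s)|k|^{-1}+C\sigma^2,\label{theta0}\\
|\Theta_s'(k)+y(k^{-2}+3k^{-4})|&\leq A\alpha^{-1}\omega(\tau-s)|k|^{-4}+C\sigma^2|k|^{-1}.\label{theta1}
\end{align}

\begin{lemma}\label{ubounds}
Let $u(x)=\RRe(D_t(x+i)-D_t(i))$. There is a real $\beta$ with $|\beta|\leq\frac45\eps\,\omega(\tau)$ such that, for $|x|\leq R$,
\begin{equation}\label{uest}
|u(x)-\beta x|\leq A(\alpha^{-1}|x|+\eps x^2)(1+|x|)^4\omega(\tau),\qquad|u(x)|\leq A\eps\min(|x|,1).
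\end{equation}
\end{lemma}
\begin{proof}
By \eqref{theta0} and \eqref{occupation}, $\int_0^S|\Theta_s(k_s)|ds\leq A\eps$. So \eqref{cancel} and \eqref{Gbound} give
\begin{equation}\label{kprime}
k_s'(z)=\frac{z}{k_s}(1+\OO(\eps)).
\end{equation}

We first show that the term $D_{t(S)}(k_S(z))$ in \eqref{key} can be written as $b_1(z)+b_2(z)$, where
\begin{equation}\label{boundary}
|b_1'|\leq\sigma^{\chi/2}\omega(\tau),\qquad|b_2|\leq A\alpha^{-1},\qquad|b_2'|\leq A\alpha^{-1}|z|^5\omega(\tau).
\end{equation}
Suppose that $S=S_0$, and take $b_2=0$. By \eqref{koebe}, $|D_{t(S)}'(k_S)|\leq A/\IIm k_S$. Then \eqref{kprime} and \eqref{flowbounds} give $|b_1'|\leq A|z|^3/S_0\leq\sigma^{19/10}$. This is enough, because $\omega(\tau)\geq\sigma^{4/3}/C$.

Otherwise $S=\tau$ and $t(S)=0$. We then take $b_1=\log(F_0'(a_j+\sigma k_S)/k_S)$ and $b_2=\log(k_S/G(k_S))$. The bounds on $b_2$ follow from \eqref{Gbound}, \eqref{kprime} and \eqref{flowbounds}. For $b_1$, we use (S3) when $\sigma|k_S|\leq\ell/C$, and \eqref{koebe} otherwise. Since $|k_S|\leq A|z|^2\IIm k_S$ and $\sigma/\ell\leq\sigma^\chi$, this gives
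\[|b_1'|\leq C|z|^2\min\Bigl(\frac\sigma\ell,\frac1{|k_S|}\Bigr)\frac{|z|}{|k_S|}\leq C|z|^3\sigma^{2\chi/3}|k_S|^{-4/3}\leq CR^5\sigma^{2\chi/3}(1+\tau)^{-2/3}.\]
This proves \eqref{boundary}. As $R\sigma^{\chi/2}\to0$, it follows from \eqref{key} that $|u(x)|\leq A\eps$ for all $|x|\leq R$.

Now differentiate \eqref{key}. The last term in \eqref{theta1} contributes at most $C\sigma^2|z|^3\log\sigma^{-1}\leq\sigma^{1/2}\omega(\tau)$. For the other terms, \eqref{kprime}, \eqref{flowbounds} and \eqref{conv} give
\begin{equation}\label{Dgeneral}
|D_t'(z)|\leq A\eps|z|^4\int_0^S\frac{\omega(\tau-s)}{(1+s)^{3/2}}\,ds+A\alpha^{-1}|z|^5\omega(\tau)\leq A\eps|z|^5\omega(\tau).
\end{equation}
For $|x|\leq1$ we can be more precise. By \eqref{flowbounds} and \eqref{kprime},
\[\frac1{k_s}=\frac{1+\OO(\eps+|x|)}{i(1+2s)^{1/2}},\qquad k_s'=\frac{1+\OO(\eps+|x|)}{(1+2s)^{1/2}} .\]
Hence $-(k_s^{-2}+3k_s^{-4})k_s'=\kappa(s)+\OO((\eps+|x|)(1+s)^{-3/2})$. Using $\eps^2\leq\alpha^{-1}$, we obtain
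\begin{equation}\label{Dlocal}
D_t'(x+i)=\beta+\OO\bigl((\alpha^{-1}+\eps|x|)\omega(\tau)\bigr),\qquad\beta=\int_0^Sy(\tau-s)\kappa(s)\,ds .
\end{equation}
The bound on $\beta$ follows from (B1) and \eqref{conv}. Integrating \eqref{Dlocal} for $|x|\leq1$, and \eqref{Dgeneral} for $|x|>1$, gives the remaining assertions.
\end{proof}

\begin{lemma}\label{improve}
At time $t$ we have $|y_j|\leq\frac9{10}\eps\,\omega(\tau)$ and $\|\nu_j-\nu_*\|\leq\frac12\alpha^{-1}\omega(\tau)$. Moreover,
\begin{equation}\label{mass}
\int_{I_j}|F_t'(x+i\sigma)|^{-\alpha}dx=\sigma Z_*e^{-\alpha\RRe D_t(i)}\bigl(1+\OO(\omega(\tau))\bigr).
\end{equation}
\end{lemma}
\begin{proof}
Write $\omega=\omega(\tau)$. By the definitions of $D_t$ and $u$,
\[\nu_j(dx)=Z^{-1}q(x)e^{-\alpha u(x)}\mathbf 1_{\{|x|\leq R\}}\,dx,\]
and the integral in \eqref{mass} equals $\sigma Z_*e^{-\alpha\RRe D_t(i)}Z$. By \eqref{uest},
\[\alpha|u|\leq A\alpha^{1/4}\min(|x|,1)\leq\tfrac{\alpha}{6}\log(1+x^2)+A.\]
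So \eqref{qbound} gives $qe^{\alpha|u|}\leq A\alpha^{1/2}(1+x^2)^{-\alpha/3}$, and we may estimate integrals by \eqref{moments}. We also have $|u|\leq A\eps|x|(1+|x|)^5\omega$. The tail $\int_{|x|>R}|x|^5q\,dx\leq\sigma^{10}$ is negligible in what follows. First,
\[|Z-1|\leq A\alpha\langle|x|(1+|x|)^5\rangle\eps\omega\leq A\alpha^{-1/4}\omega,\]
which proves \eqref{mass}. Next,
\[\|\nu_j-\nu_*\|\leq A\alpha\langle|x|^3(1+|x|)^8\rangle\eps\omega+A|Z-1|\,\|\nu_*\|\leq A\alpha^{-5/4}\omega .\]
Finally, $q$ is even and $|e^{-\alpha u}-1+\alpha u|\leq\alpha^2u^2e^{\alpha|u|}$. Therefore, by \eqref{uest},
\[Zy_j=-\alpha\beta\int_{-R}^Rx^2q\,dx+\OO\bigl(\alpha(\alpha^{-2}+\eps\alpha^{-3/2})\omega\bigr)+\OO(\alpha^{2}\eps^2\alpha^{-3/2}\omega).\]
Both error terms are $\OO(\alpha^{-1/4}\eps\omega)$. By \eqref{qbound}, $|y_j|\leq(\frac45+A\alpha^{-1/4})\eps\omega$. The lemma follows if $\alpha_0$ is large enough.
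\end{proof}

This completes the proof of Theorem \ref{stability}.

\section{Scaling limits for notched seeds}\label{slitlimit}

\begin{theorem}\label{Main1}
There is an absolute constant $\alpha_0$ with the following property. Fix $\alpha\geq\alpha_0$ and $T>0$, and let $\Phi_0=\Psi\circ f_{c_0}$ be a notched seed satisfying \eqref{notch}. In the limit \eqref{regime}, for every compact $\mathcal K\subset\Delta$,
\[\sup_{t\leq T}\ \sup_{z\in\mathcal K}|\Phi_{n(t)}(z)-\Psi(f_t(z))|\to0\quad\text{in probability}.\]
For each $t\leq T$, the cluster $K_{n(t)}$ converges in probability, in the Hausdorff metric, to the union of $\CC\setminus\Psi(\Delta)$ and the arc $\Psi((1,1+d(t)])$. Furthermore, $n(T)\leq\sigma/\capc$ with probability tending to $1$.
\end{theorem}
\begin{proof}
Work on the event of Proposition \ref{average}, and let $F$ be the admissible chain given there. Since $N=1$, we have $\xi_1[p]=0$. By Theorem \ref{stability}, each $\mu_t$ gives mass at least $1-2\sigma^4$ to $[-C\sigma^{1/3},C\sigma^{1/3}]$. Apply Lemma \ref{loewnerstab}, with $Y$ fixed, to $F$ and to the chain driven by $\delta_0$. The latter corresponds to $\Psi\circ f_{c_0+t}$, which tends to $\Psi\circ f_t$. Since $0\leq t_{n(t)}-t\leq\bar c$, we obtain uniform convergence of $\Phi_{n(t)}$ on each circle $|z|=e^Y$. The maximum principle extends this to compact subsets of $\Delta$.

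By Carath\'eodory's kernel theorem \cite{Pom75}, the clusters eventually lie in any given neighbourhood of the limit set, and they approximate each of its boundary points. Its interior points belong to $\CC\setminus\Psi(\Delta)$, which is contained in every cluster. This proves Hausdorff convergence.

Finally, let $m_k=\EE[c_k\mid\mathcal F_{k-1}]$. On the event of Proposition \ref{average}, \eqref{drift} and \eqref{koebe} give, for $k\leq n(T)$,
\[m_k\geq C^{-1}\capc\,\sigma(\ell/\sigma)^\alpha\geq C^{-1}\capc\,\sigma^{1-\alpha_0/2}\geq\capc\,\sigma^{-2}.\]
Let $n'$ be the minimum of $n(T)$ and the first $k$ with $m_{k+1}<\capc\sigma^{-2}$. Then $n'=n(T)$ on this event. By optional stopping, $\capc\sigma^{-2}\EE n'\leq\EE t_{n'}\leq T+1$. Markov's inequality completes the proof.
\end{proof}

\section{Scaling limits for seeds with tips}\label{pathlimit}

In this section $\ell=1$. For measurable $p\colon[0,T]\to[p_0,1]^N$, let $F[p]$ be the chain driven by $\sum_jp_j\delta_{\xi_j[p]}$. We first show that the quantities $B_j$ in \eqref{weights} exist and depend continuously on $p$. For a small $r_0>0$, to be chosen, let
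\[\mathcal C=\{k\in\HH\colon|\RRe k|\leq\tfrac14\IIm k,\ |k|\leq r_0\},\qquad\Lambda_j[p](t,k)=\log\Bigl|\frac{F_t[p]'(\xi_j[p](t)+k)}{2\sin(k/2)}\Bigr| .\]

\begin{lemma}\label{amplitude}
As $k\to0$ in $\mathcal C$, $\Lambda_j[p](t,k)$ converges to a limit $\log B_j[p](t)$. For $k\in\mathcal C$ and $0\leq s\leq t\leq T$,
\begin{align*}
|\Lambda_j[p](t-s,k)-\log B_j[p](t)|&\leq C(|k|+s^{1/2}),\\
|\log B_j[p](t)-\log B_j[\tilde p](t)|&\leq C\int_0^t|p-\tilde p|(t-s')\,\frac{ds'}{\sqrt{s'}} .
\end{align*}
\end{lemma}
\begin{proof}
Let $k_s=h_s(\xi_j(t)+k_0)-\xi_j(t-s)$, where $k_0\in\mathcal C$. Then
\[\partial_sk=-p_j\cot\frac k2+U_s(k),\qquad U_s(k)=\sum_{m\neq j}p_m\Bigl(\cot\frac{\xi_j-\xi_m}{2}-\cot\frac{k+\xi_j-\xi_m}{2}\Bigr),\]
with $p$ and $\xi$ evaluated at time $t-s$. Differentiating $\log(k_s'\sin(k_s/2))$ gives
\begin{equation}\label{Lambda}
\Lambda_j(t,k_0)=\Lambda_j(t-s,k_s)+\int_0^s\RRe H_{s'}(k_{s'})\,ds',\qquad H_s=\frac{p_j}2+U_s'+\frac12U_s\cot\frac k2 .
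\end{equation}
Since $U_s(0)=0$, the function $H_s$ is analytic near $0$.

Choose $r_0\leq r/2$ so that $F_0'(a_j+k)/k$ is analytic and non-zero for $|k|\leq2r_0$, and so that $|\partial_sk^2+4p_j|\leq p_0/2$ for $|k|\leq r_0$. The set $\{-k^2\colon|\RRe k|\leq\frac14\IIm k\}$ is a convex sector, and it contains $-\partial_sk^2$. So $k_s$ stays in $\mathcal C$ until $|k_s|=r_0$, and until then $3p_0s\leq|k_s|^2\leq|k_0|^2+5s$. Afterwards $\IIm k_s\geq r_0/2$. Thus $|k_s|\geq s^{1/2}/C$ throughout, and $k_s$ stays in
\[\Omega=\mathcal C\cup\{r_0/2\leq\IIm k\leq C\}.\]
On $\Omega$, the functions $\Lambda_j(0,\cdot)$, $H_s$, $U_s$ and $\cot(k/2)-2/k$ are bounded and Lipschitz. By Lemma \ref{gap}, $H_s$ and $U_s$ are also Lipschitz in $p$ and $\xi$.

Let $\tilde k_s$ be the flow line for weights $\tilde p$, started at $\tilde k_0\in\mathcal C$. Gr\"onwall's lemma gives $|\xi[p]-\xi[\tilde p]|\leq C\int_0^t|p-\tilde p|$ on $[0,t]$. The singular part of the vector field contributes
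\[2p_j\frac{k-\tilde k}{k\tilde k}-\frac{2(p_j-\tilde p_j)}{\tilde k}\]
to $\partial_s(k-\tilde k)$. If both points lie in $\mathcal C$, then $\RRe(1/(k\tilde k))<0$. Otherwise $|k\tilde k|\geq s^{1/2}/C$. In either case,
\[\partial_s|k-\tilde k|\leq Cs^{-1/2}\bigl(|k-\tilde k|+|p-\tilde p|(t-s)\bigr)+C\int_0^t|p-\tilde p| .\]
Gr\"onwall's lemma and \eqref{Lambda} with $s=t$ now give
\[|\Lambda_j[p](t,k_0)-\Lambda_j[\tilde p](t,\tilde k_0)|\leq C|k_0-\tilde k_0|+C\int_0^t|p-\tilde p|(t-s)\frac{ds}{\sqrt s}.\]
This proves the existence of the limit, the second assertion, and the first assertion for $s=0$. Letting $k_0\to0$ in \eqref{Lambda} then gives $|\log B_j(t)-\log B_j(t-s)|\leq Cs^{1/2}$, which completes the proof.
\end{proof}

Put $\Pi_j[p]=B_j[p]^{-\alpha}/\sum_mB_m[p]^{-\alpha}$. Solutions of \eqref{xiode}--\eqref{weights} correspond to fixed points of $\Pi$.

\begin{lemma}\label{approxfixed}
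The weights $p$ of an admissible chain satisfy $\int_0^T|p-\Pi[p]|\,dt\to0$ as $\sigma\to0$, uniformly over admissible chains.
\end{lemma}
\begin{proof}
Since $p_j\geq p_0$, we have $\tau_j(t)\geq S_0$ for all $j$ once $t\geq C\sigma^{1/20}$. Consider such a $t$, and apply \eqref{key} with $z=i$ and $S=S_0$. By \eqref{theta0} and \eqref{flowbounds}, the integral there is at most
\[A\int_0^{S_0}\omega(S_0-s)(1+s)^{-1/2}ds+C\sigma^2S_0\leq AS_0^{-1/6}+C\sigma^{1/20}.\]
Let $t'=t(S_0)$ and $w=\xi_j(t')+\sigma k_{S_0}(i)$. Then $t-t'\leq C\sigma^{1/20}$ and $k_{S_0}(i)=i(2S_0)^{1/2}(1+\OO(\eps))$. In particular, $Y=\IIm w$ is comparable to $\sigma^{1/40}$. Using \eqref{Gbound}, we obtain
\[\RRe D_t(i)=\log\sigma+\log\frac{|F_{t'}'(w)|}{|w-\xi_j(t')|}+o(1).\]
By Theorem \ref{stability}, the vector fields of $F$ and $F[p]$ differ by at most $C\sigma^{1/3}Y^{-2}$ at heights above $Y/4$. So Lemma \ref{loewnerstab} allows us to replace $F$ by $F[p]$ here, with error $C\sigma^{1/3}Y^{-7}=o(1)$. By \eqref{drift}, we may also replace $\xi_j$ by $\xi_j[p]$, and $w-\xi_j[p](t')\in\mathcal C$. Lemma \ref{amplitude} then gives
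\[\RRe D_t(i)=\log(\sigma B_j[p](t))+o(1).\]
Substituting in \eqref{mass} and using (B2), we find that $p_j(t)=\Pi_j[p](t)+o(1)$. All errors are uniform.
\end{proof}

\begin{theorem}\label{Main2}
Fix $\alpha\geq\alpha_0$ and $T>0$, and let $\Phi_0$ be a seed with tips. Then \eqref{xiode}--\eqref{weights} has a unique solution $(\varphi_t)_{t\leq T}$ with continuous positive weights. In the limit \eqref{regime}, for every compact $\mathcal K\subset\Delta$,
\[\sup_{t\leq T}\ \sup_{z\in\mathcal K}|\Phi_{n(t)}(z)-\varphi_t(z)|\to0\quad\text{in probability},\]
and $n(T)\leq\sigma/\capc$ with probability tending to $1$.
\end{theorem}
\begin{proof}
Let $\|p\|_\lambda=\int_0^Te^{-\lambda t}|p(t)|dt$. By Lemma \ref{amplitude},
\[\|\Pi[p]-\Pi[\tilde p]\|_\lambda\leq C\lambda^{-1/2}\|p-\tilde p\|_\lambda .\]
Choose $\lambda$ so that the factor is at most $1/2$. Then
\[\|p-\tilde p\|_\lambda\leq2\|p-\Pi[p]\|_\lambda+2\|\tilde p-\Pi[\tilde p]\|_\lambda .\]
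Admissible chains exist for all small $\sigma$, by Proposition \ref{average}. By Lemma \ref{approxfixed}, their weights converge in $L^1$ as $\sigma\to0$, uniformly over admissible chains, to a fixed point $p^\infty$ of $\Pi$ with values in $[p_0,1]^N$. Since $\Pi[p^\infty]$ is continuous by Lemma \ref{amplitude}, this gives a solution of \eqref{xiode}--\eqref{weights}. Any other solution has weights that are bounded below on $[0,T]$. The same inequality, with a smaller value of $p_0$, therefore proves uniqueness.

By \eqref{drift} and the convergence of the weights, the centres converge uniformly to $\xi[p^\infty]$. So Lemma \ref{loewnerstab}, with $Y$ fixed, shows that admissible chains converge to $F[p^\infty]$. Proposition \ref{average} transfers this to $\Phi_{n(t)}$, as in the proof of Theorem \ref{Main1}. The bound on $n(T)$ is also proved as there.
\end{proof}

\begin{remark}
Apart from the bounds on $n(T)$, the random model enters only through Proposition \ref{average}. In the model $\mathrm{ALE}(\alpha,\eta)$ of \cite{STV19}, the angle $\theta_n$ has conditional density proportional to $|\Phi_{n-1}'(e^{\sigma+i\theta})|^{-\eta}$. Identity \eqref{sizebias} still holds if $\gamma$ is defined with the exponent $\alpha+\eta$, and the capacities up to time $T$ are at most $C\capc\sigma^{-|\alpha|}$. Hence the convergence of maps in Theorems \ref{Main1} and \ref{Main2} holds for $\mathrm{ALE}(\alpha,\eta)$ whenever $\alpha+\eta\geq\alpha_0$ and $\capc\leq\sigma^{|\alpha|+24}$, with $\alpha+\eta$ in place of $\alpha$ in \eqref{notch} and \eqref{weights}. Higgs \cite{Hig23} conjectured this dependence on $\alpha+\eta$ in the regime where $\sigma$ is much smaller than the particles, which we do not treat.
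\end{remark}

\end{document}
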